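\documentclass[11pt]{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,urlcolor=blue,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\fp}{\mathfrak p}

\title{Points of bounded height over abelian extensions\\ with restricted ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that points of bounded height on a variety of positive Kodaira dimension are never Zariski dense over an abelian extension of a number field in which a positive proportion of the primes have bounded ramification. This includes every $\Z_\ell^d$-extension.
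\end{abstract}

\section{Introduction}

Northcott's theorem can fail over an infinite abelian extension of a number field, and one would like to know which varieties then carry a dense set of points of bounded height. By analogy with the Bombieri--Lang conjecture, varieties of general type should not. We prove this, and more, under a condition on ramification.

Throughout, $K$ is a number field and $L/K$ is an abelian extension with the following property: for some integer $e$, the primes of $K$ whose ramification index in $L$ is at most $e$ have positive lower density. For example, $L$ may be the maximal abelian extension unramified outside a finite set. Varieties are integral over $K$, and $h$ is the absolute logarithmic Weil height. The Kodaira dimension of a variety is that of a smooth projective model of a geometric component.

\begin{theorem}\label{thm:main}
Let $Y\subseteq\PP^m$ be a variety over $K$ of positive Kodaira dimension. For every $B$, the set
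\[
\{P\in Y(L): h(P)\le B\}
\]
is not Zariski dense in $Y$.
\end{theorem}

Roots of unity of $\ell$-power order, and $\ell$-power torsion points of a CM elliptic curve, show that Kodaira dimensions $-\infty$ and $0$ must be excluded. The height bound is also needed, since a hyperelliptic curve has infinitely many points over the compositum of all quadratic extensions. Our proof does not reach $L=K^{\rm ab}$, where every prime is infinitely ramified.

Brunebarbe~\cite{Brunebarbe} showed that every subvariety of $\mathcal A_g(N)$ is of general type when $N>12g$. Bounded Faltings height implies bounded Weil height~\cite{Faltings}. Hence, for such $N$, only finitely many principally polarised abelian varieties of dimension $g$ with level $N$ structure over $L$ have stable Faltings height at most $B$.

Theorem~\ref{thm:main} comes from a result about arbitrary varieties. Fix a set $\cP$ of rational primes of positive lower density and, above each $p\in\cP$, a prime $\fp$ of $K$ with $K_\fp=\Q_p$ and ramification index at most $e$ in $L$. Let $\sigma_p\in G=\operatorname{Gal}(L/K)$ be a Frobenius element at $\fp$. On points of bounded height, these automorphisms turn out to be given by rational maps.

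\begin{theorem}\label{thm:structure}
Let $Y\subseteq\PP^m$ be a variety over $K$ and let $\Sigma\subseteq Y(L)$ be a Zariski dense set of bounded height. There exist a variety $X$, a dominant rational map $\pi:X\dashrightarrow Y$ and commuting dominant rational maps $\psi_p:X\dashrightarrow X$, one for each sufficiently large $p\in\cP$ and all defined over $K$, with the following property. There is a Zariski dense sequence $P_i'\in X(L)$ such that $\pi(P_i')\in\Sigma$ and, for each such $p$,
\[
\psi_p(P_i')=\sigma_p(P_i')\qquad\text{for all large }i.
\]
\end{theorem}

Earlier work on heights in abelian extensions restricts either the field or the points. Bombieri and Zannier~\cite{BZ} proved Northcott's theorem for abelian extensions of bounded exponent. The results of~\cite{AD,AZ,BS,FP} concern points of sufficiently small height. Loxton's theorem~\cite{Loxton}, used in~\cite{DZ,JXZ}, describes cyclotomic points which are integral and have bounded conjugates. Theorem~\ref{thm:structure} allows any height bound, arbitrary denominators and any base field. It goes in the opposite direction to the work of Borger and de Smit~\cite{BdS}, who generate abelian extensions from commuting Frobenius lifts.

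We use the technique of OpenAI~\cite{OpenAI}, in which the divisibility given by powers of $y^p-\sigma_py$ is summed over many primes in one determinant, with the change of basis in the form given by Kerr~\cite[Lemmas 2 and 4]{Kerr}. We have no zero estimate here, so we apply it on the unknown variety of relations among the conjugates of our points. This shows that $\sigma_p$ multiplies degrees by about $p$. If the conjugates had infinite transcendence degree, a multiple of $\log p$ would then be close to an integer for too many $p$. Finite generation follows from an inequality of Zhang~\cite{Zhang}.

\paragraph{Analytic input}
Put $k=e[K:\Q]$. For $0<\eta\le1/2$ and $B\ge0$, call a finite set $\cQ\subset\cP$ \emph{$(\eta,B)$-large} if
\[
\sum_{p\in\cQ}\frac{\log p}{p}>\frac{48k(1+2B)}{\eta^2}.
\]

\begin{lemma}\label{primes}
{\rm(i)} Given $\eta$ and $B$, there is a $C$ such that $\cP\cap[Q/C,Q)$ is $(\eta,B)$-large for all large $Q$.

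{\rm(ii)} Given $c>0$, there is an $\varepsilon>0$ such that $\sum(\log p)/p$ diverges when taken over the $p\in\cP$ for which the fractional part $\{c\log p\}$ is at least $\varepsilon$.
\end{lemma}
\begin{proof}
Let $\rho>0$ be less than the lower density of $\cP$. Partial summation gives
\[
\sum_{p\in\cP\cap[Q/C,Q)}\frac{\log p}{p}\ge\rho\log C-2
\]
whenever $Q/C$ is large, which proves (i). By the prime number theorem, the primes $p<Q$ with $\{c\log p\}<\varepsilon$ contribute $(\varepsilon+o(1))\log Q$. Thus any $\varepsilon<\rho$ works in (ii).
\end{proof}

\paragraph{Sequences of bounded height}
Fix a nonprincipal ultrafilter on the positive integers. The phrase ``almost all $i$'' refers to it. Let $\cB$ be the set of sequences $x=(x_i)$ in $L$ of bounded height, where two sequences are identified if they agree for almost all $i$. This is a field containing $K$; compare the globally valued fields of~\cite{GVF}. Let $h(x)$ be the limit of $h(x_i)$ along the ultrafilter. The group $G$ acts on $\cB$ and preserves $h$.

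\begin{lemma}\label{independent}
If $f_1,\ldots,f_R\in\cB$ are linearly independent over $K$, then so are their $i$-th terms for almost all $i$.
\end{lemma}
\begin{proof}
Otherwise, for almost all $i$, choose a relation with as few terms as possible and with one coefficient equal to $1$. By Cramer's rule its coefficients are quotients of minors formed from conjugates of the $i$-th terms. They lie in $K$ and have bounded height, so they take finitely many values. One relation then holds for almost all $i$, and hence in $\cB$.
\end{proof}

Normalise the valuations $\nu$ of $L$ above $\fp$ by $\nu(p)=e$. Their nonzero values have absolute value at least $1$. Since $G$ is abelian, $\sigma_p$ is a Frobenius element for all of them. Hence, for $\alpha\in L$ and $r\ge1$,
\begin{equation}\label{frob}
\nu(\alpha)\ge0\quad\Longrightarrow\quad\nu\bigl(\sigma_p^r\alpha-\alpha^{p^r}\bigr)\ge1.
\end{equation}

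\paragraph{Monomials}
A \emph{weight} is a finite formal sum $w=\sum w_y[y]$ with $y\in\cB$ and real $w_y\ge0$. Put
\[
|w|=\sum w_y,\qquad h(w)=\sum w_yh(y).
\]
For a finite set $t=\{t_1,\ldots,t_n\}$ write $[t]=[t_1]+\cdots+[t_n]$. Let $K(w)$ be the field generated by the support of $w$. The \emph{monomials of $w$} are the products $\prod y^{m_y}$ with integers $0\le m_y\le w_y$, and $V(w)\subset\cB$ is their span over $K$. For a finitely generated field $F$ with $K(w)\subseteq F\subset\cB$, define
\[
v_F(w)=\sum_t[F:K(t)]\prod_{y\in t}w_y,
\]
where $t$ runs over the transcendence bases of $F/K$ contained in the support of $w$.

To interpret this, let $S$ be a finite set of generators of $F$ containing the support, and let $X_S\subseteq(\PP^1)^S$ be the projective variety with generic point $(y)_{y\in S}$. Let $n=\dim X_S$, let $H_y$ be the pullback of $\mathcal O(1)$ from the factor indexed by $y$, and put $H_w=\sum w_yH_y$. These classes are nef and $H_y^2=0$, so $n!\,v_F(w)=H_w^n$. The multigraded Hilbert polynomial gives
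\begin{equation}\label{hilbert}
\dim V(Dw)\sim v_F(w)D^n\qquad(D\to\infty),\qquad\text{if }F=K(w).
\end{equation}

If $y$ is algebraic over $K(w)$, define its \emph{degree} $d_w(y)$ by
\[
v_F(w+a[y])=v_F(w)\bigl(1+a\,d_w(y)\bigr),
\]
where $F$ is any finite extension of $K(w)$ containing $y$. Equivalently,
\[
d_w(y)=n\,\frac{H_yH_w^{n-1}}{H_w^n}.
\]
If $y$ is transcendental over $K(w)$, put $d_w(y)=\infty$. By the exchange property of transcendence bases, $d_w(y)=0$ if and only if $y$ is algebraic over $K$.

We need two inequalities for nef real classes $H,H'$ on a projective variety of dimension $n$. The Hodge index inequality~\cite[\S1.6]{Lazarsfeld} states that $(H'^2H^{n-2})(H^n)\le(H'H^{n-1})^2$. Siu's inequality~\cite[Theorem 2.2.15]{Lazarsfeld} states that $H-H'$ is big if $H^n>nH'H^{n-1}$. We apply both on a geometric component.

\begin{lemma}\label{degrees}
{\rm(i)} Let $S\subset\cB$ be finite and nonempty, and let $n$ be the transcendence degree of $K(S)$. There is a weight $w$ supported in $S$ with $|w|=1$ and $d_w\le n$ on $S$. There is also a transcendence basis $t\subseteq S$ with $d_{[t]}\le n$ on $S$.

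{\rm(ii)} If $w_0$ is supported in $S$, $|w_0|=1$ and $d_{w_0}(x)<1/2$, then for every weight $w$,
\[
d_w(x)\le\frac12\max_{y\in S}d_w(y).
\]

{\rm(iii)} Let $F$ be finite over $K(w)(y,z)$ and let $a,b,\theta>0$. If $d_w(y)$ and $d_w(z)$ are finite, then
\begin{equation}\label{hodge}
v_F(w+a[y]+b[z])\le v_F(w)\bigl(1+a\,d_w(y)+b\,d_w(z)+2ab\,d_w(y)d_w(z)\bigr).
\end{equation}
If $b\,d_w(z)\le1$, then, whether or not $d_w(y)$ is finite,
\begin{equation}\label{ratio}
\frac{v_F(w+\theta a[y]+b[z])}{v_F(w+a[y])}\le\frac{1+b\,d_w(z)}{1+a\,d_w(y)}+3\theta.
\end{equation}
\end{lemma}
\begin{proof}
For (i), put $F=K(S)$ and maximise $v_F(w)$ subject to $|w|=1$. The maximum is positive and $v_F(w+a[y])\le(1+a)^nv_F(w)$ for $y\in S$. Letting $a\to0$ gives $d_w(y)\le n$. Next choose $t$ to maximise $[F:K(t)]$. Then $d_{[t]}(y)$ is a sum of at most $n$ quotients $[F:K(t')]/[F:K(t)]$, each at most $1$.

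For (ii), we may assume that $x$ is transcendental over $K$ and that the maximum is finite. By Siu's inequality, $H_{w_0}-2H_x$ is big on $X_{S\cup\{x\}}$. Its pullback to the variety obtained by adjoining the support of $w$ is therefore numerically equivalent to an effective real divisor. The dimension $n$ of this variety is the transcendence degree of $K(w)$. Intersecting with $H_w^{n-1}$ gives the result.

For (iii), the coefficient of $ab$ in $v_F(w+a[y]+b[z])/v_F(w)$ is $n(n-1)H_yH_zH_w^{n-2}/H_w^n$. Applying the Hodge index inequality to $H'=H_y+\lambda H_z$ and optimising over $\lambda>0$ gives
\[
(H_yH_zH_w^{n-2})(H_w^n)\le2(H_yH_w^{n-1})(H_zH_w^{n-1}).
\]
This proves~\eqref{hodge}, which implies~\eqref{ratio} when $d_w(y)$ is finite. If $d_w(y)=\infty$, every transcendence basis occurring in~\eqref{ratio} contains $y$, and the quotient equals $\theta(1+b\,d_w(z))\le2\theta$.
\end{proof}

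\paragraph{Ranks modulo primes}
Fix a weight $w$ and an element $y\in\cB$. For $p\in\cP$, let $\mathcal O_\fp\subset K$ be the valuation ring of $\fp$, and let $\Lambda_p(w)$ be the $\mathcal O_\fp$-lattice in $V(w)$ spanned by the monomials of $w$. For real $j$, let $I_p^j$ be the $\mathcal O_\fp$-module of all $f\in\cB$ such that, for almost all $i$,
\[
\nu(f_i)\ge j+\sum_z\lfloor w_z\rfloor\min\{0,\nu(z_i)\}
\qquad\text{for every }\nu\text{ above }\fp\text{ with }\nu(y_i)\ge0.
\]
Note that $\Lambda_p(w)\subseteq I_p^0$. The next lemma limits how far the rank of this lattice can drop modulo $I_p^j$.

\begin{lemma}\label{determinant}
Let $R=\dim V(w)$ and let $\cQ\subset\cP$ be finite. Suppose that for each $p\in\cQ$ we have $j_p\ge0$ and a submodule $\Lambda_p'\subseteq I_p^0$, generated by $R_p$ elements, such that $\Lambda_p(w)\subseteq\Lambda_p'+I_p^{j_p}$. Then
\[
\sum_{p\in\cQ}j_p\Bigl(1-\frac{R_p}R\Bigr)\log p\le k\Bigl(h(w)+h(y)\max_pj_p+\log R\Bigr).
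\]
\end{lemma}
\begin{proof}
Choose monomials $\mu_1,\ldots,\mu_R$ forming a basis of $V(w)$. By Lemma~\ref{independent}, for almost all $i$ there are $g_1,\ldots,g_R\in G$ such that
\[
\Delta=\det(g_a\mu_{b,i})_{a,b}\ne0.
\]
We apply the product formula to $\Delta$, weighting the places as in the definition of $h$. At each place, scale row $a$ by an element of absolute value $\prod_z\max\{1,|g_az_i|\}^{-\lfloor w_z\rfloor}$. All entries then have absolute value at most $1$. The scalings contribute at most $R\sum_zw_zh(z_i)$ in total, and the scaled determinants at the infinite places contribute at most $R\log R$.

Let $\nu$ lie above $\fp$, with $p\in\cQ$, and let $b_\nu$ be the number of $a$ with $\nu(g_ay_i)<0$. Apply the hypothesis to the valuations $\nu\circ g_a$ for the remaining rows. For almost all $i$, it shows that the scaled matrix is the sum of an integral matrix of rank at most $R_p+b_\nu$ and a matrix whose entries have valuation at least $j_p$. Its determinant therefore has valuation at least $j_p(R-R_p-b_\nu)$.

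The places above $\fp$ have total weight $1/[K:\Q]$, and valuation $1$ corresponds to absolute value $p^{-1/e}$. Since $\nu(g_ay_i)<0$ implies $\nu(g_ay_i)\le-1$, the terms $b_\nu$ cost at most $Rh(y_i)\max j_p$ in total. Hence
\[
0\le R\sum_zw_zh(z_i)+R\log R+Rh(y_i)\max_pj_p-\frac1k\sum_{p\in\cQ}j_p(R-R_p)\log p.
\]
Now take the limit along the ultrafilter.
\end{proof}

We use this twice, to bound the effect of $\sigma_p$ on degrees from below and from above.

\begin{lemma}\label{lower}
Let $y\in\cB$, let $\cQ$ be $(\eta,h(y))$-large, and let $A>0$. If $w$ is a weight with $h(w)\le A$ and
\[
d_w(\sigma_py)\le(1-\eta)p/A\qquad\text{for all }p\in\cQ,
\]
then $d_w(y)<1/A$.
\end{lemma}
\begin{proof}
Suppose that $A\,d_w(y)\ge1$. For $\varepsilon>0$ put
\[
\theta=\eta/12,\qquad w'=w+\varepsilon[y]+\varepsilon\sum_{p\in\cQ}[\sigma_py],\qquad F=K(w').
\]
We apply Lemma~\ref{determinant} to the weight $D(w'+A[y])$ and the element $y$, where $DA$ is a large integer, with $j_p=\lfloor\theta DA/p\rfloor$.

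Fix $p$ and write $z=\sigma_py$ and $s=z-y^p$. Each monomial of our weight has the form
\[
\mu y^{pa+b}=\mu y^b(z-s)^a,\qquad 0\le b<p,\quad 0\le a\le DA/p,
\]
where $\mu$ is a monomial of $Dw'$. Expand in powers of $s$. By~\eqref{frob}, the terms with exponent at least $j_p$ lie in $I_p^{j_p}$. The other terms lie in
\[
\Lambda_p'=\Lambda_p\bigl(D(w'+\theta A[y]+(A/p)[z])\bigr).
\]
This lattice is contained in $I_p^0$, because $y_i$ and $z_i$ are integral at the valuations used to define $I_p^0$.

Divide the conclusion of Lemma~\ref{determinant} by $D$. Let $D\to\infty$, using~\eqref{hilbert}, and then let $\varepsilon\to0$. By~\eqref{ratio}, the limit of $R_p/R$ is at most $(2-\eta)/2+3\theta=1-\eta/4$. We obtain
\[
\frac{\eta^2A}{48}\sum_{p\in\cQ}\frac{\log p}p\le k\bigl(h(w)+2Ah(y)\bigr),
\]
which is impossible since $\cQ$ is $(\eta,h(y))$-large.
\end{proof}

\begin{lemma}\label{upper}
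Let $y\in\cB$, $p\in\cP$, $r\ge1$ and $A>0$. If $w$ is a weight with
\[
d_w(y)\le\frac1{p^rA}\qquad\text{and}\qquad\log p>24k\Bigl(\frac{h(w)}A+2h(y)\Bigr),
\]
then $d_w(\sigma_p^ry)<7/A$. In particular, $\sigma_p^ry$ is algebraic over $K(w)$.
\end{lemma}
\begin{proof}
Write $z=\sigma_p^ry$ and $s=z-y^{p^r}$, and suppose that $A\,d_w(z)\ge7$. Put $w'=w+\varepsilon[y]+\varepsilon[z]$. We apply Lemma~\ref{determinant} to $D(w'+A[z])$ and $y$, where $DA$ is a large integer, with $\cQ=\{p\}$ and $j_p=\lfloor DA/12\rfloor$. Expanding $z^a=(y^{p^r}+s)^a$ for $a\le DA$ shows, as above, that we may take
\[
\Lambda_p'=\Lambda_p\bigl(D(w'+(A/12)[z]+p^rA[y])\bigr).
\]
By~\eqref{ratio} with $y$ and $z$ interchanged, the limit of $R_p/R$ as $D\to\infty$ and then $\varepsilon\to0$ is at most $2/8+3/12=1/2$. Hence $A\log p\le24k(h(w)+2Ah(y))$, contrary to assumption.
\end{proof}

\paragraph{Transcendence degree}
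Fix $x\in\cB$ transcendental over $K$, and let
\[
\cP_x=\{p\in\cP:\log p>24k(1+2h(x))\}.
\]
For $\cQ\subseteq\cP_x$, let $\langle\cQ\rangle$ be the set of positive integers whose prime factors lie in $\cQ$. Define $\sigma_g$ for $g\in\langle\cP_x\rangle$ by multiplicativity and put $x_g=\sigma_gx$. Note that $h(x_g)=h(x)$. Our first step is to construct weights with $|w|=1$ for which prescribed conjugates have very small degree.

\begin{lemma}\label{small}
There is a finite set $\cQ_0\subset\cP_x$ with the following property. Let $S\subset\langle\cP_x\rangle$ be finite and nonempty, and let $S_m$ be the set of products of an element of $S$ with $m$ primes from $\cQ_0$, allowing repetition. Then there is a weight $w$ supported in $\{x_g:g\in S_m\}$ such that $|w|=1$ and
\[
d_w(x_g)\le2^{-m}(m+1)^{\#\cQ_0}\,\#S\qquad\text{for all }g\in S.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{primes}, we may take $\cQ_0=\cP_x\cap[Q/C,Q)$ to be $(1/2,h(x))$-large. Since $\#\cQ_0=o(Q)$, we may also assume that $A=Q/(2C\,\#\cQ_0)$ exceeds $2$ and $h(x)$. Lemma~\ref{degrees}(i) gives a weight $w_0$ supported in $\{x_p:p\in\cQ_0\}$ with $|w_0|=1$ and
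\[
d_{w_0}(x_p)\le\#\cQ_0\le p/(2A)\qquad(p\in\cQ_0).
\]
By Lemma~\ref{lower}, $d_{w_0}(x)<1/2$. Applying $\sigma_g$ and then Lemma~\ref{degrees}(ii), we get
\[
d_w(x_g)\le\frac12\max_{p\in\cQ_0}d_w(x_{gp})
\]
for every $g$ and every weight $w$. Choose $w$ by applying Lemma~\ref{degrees}(i) to $\{x_g:g\in S_m\}$, and use this inequality $m$ times.
\end{proof}

The next proof attaches a growth rate to each $\sigma_p$ and exploits its rationality. This is in the spirit of the theorem of Bieri and Groves~\cite{BG} on valuations, although we need only Newton polygons.

\begin{lemma}\label{finite}
The field $K(x_g:g\in\langle\cP_x\rangle)$ has finite transcendence degree over $K$.
\end{lemma}
\begin{proof}
We work in the space of differentials $\Omega_{\cB/K}$, on which $G$ acts semilinearly. Recall that $y$ is algebraic over $K(y_1,\ldots,y_n)$ exactly when $dy$ lies in the $\cB$-span of $dy_1,\ldots,dy_n$. Put $\omega=dx\ne0$, and let $M$ be the $\cB$-span of the $\sigma_g\omega$ with $g\in\langle\cQ_0\rangle$. Lemma~\ref{small}, with $S=\{1\}$ and $m$ large, and Lemma~\ref{upper}, with $A=1+h(x)$, show that $\sigma_q\omega\in M$ for each $q\in\cP_x$. Since $G$ is abelian, $\sigma_qM\subseteq M$. It is therefore enough to show that $M$ has finite dimension.

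Let $\cH\subseteq\cQ_0$ be maximal such that the $\sigma_g\omega$ with $g\in\langle\cH\rangle$ are linearly independent. Let $\cR$ be the skew polynomial ring over $\cB$ in commuting variables $\tau_p$, $p\in\cH$, with $\tau_pf=\sigma_p(f)\tau_p$. It is a Noetherian domain, so it has a division ring of fractions $\cD$; see~\cite{GW}. Make $M$ a left $\cR$-module by letting $\tau_p$ act as $\sigma_p$, and put $M'=\cD\otimes_\cR M$. The image of $\omega$ in $M'$, which we again denote by $\omega$, is nonzero because $\cR\omega$ is free. The group $G$ acts on $\cR$ through its coefficients, and hence on $\cD$. Each $\sigma_q$ with $q\in\cP_x$ acts semilinearly on $M'$.

For $q\in\cQ_0$ there is a relation in $M'$ of the form
\begin{equation}\label{recurrence}
\sigma_q^s\omega=\sum_{0\le l<s}a_l\,\sigma_q^l\omega,\qquad a_l\in\cD.
\end{equation}
For $q\in\cH$ it is $\sigma_q\omega=\tau_q\omega$, and otherwise it exists by maximality of $\cH$. Applying the $\sigma_g$ to these relations shows that $N=\dim_\cD M'$ is finite. If $\cH$ is empty, then $\cD=\cB$ and we are done. Suppose instead that $\ell\in\cH$.

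The degree in $\tau_\ell$ extends to a function $\deg:\cD\to\Z\cup\{-\infty\}$ such that $-\deg$ is a $G$-invariant valuation, trivial on $\cB$. Fix a basis of $M'$, and define the degree of a vector to be the largest degree of its coordinates. A change of basis alters this by a bounded amount. For each $q\in\cP_x$, take the relation~\eqref{recurrence} with $s$ minimal, so that $1\le s\le N$, and put
\begin{equation}\label{discrete}
\delta(q)=\max\Bigl\{0,\ \max_{l<s}\frac{\deg a_l}{s-l}\Bigr\}\in\frac1{N!}\Z.
\end{equation}
In particular $\delta(\ell)=1$. Extend $\delta$ to $\langle\cP_x\rangle$ by $\delta(gg')=\delta(g)+\delta(g')$. For any finite $\cQ\subset\cP_x$, induction on $g$ using~\eqref{recurrence} gives
\begin{equation}\label{growth1}
\deg\sigma_g\omega\le\delta(g)+O_\cQ(1)\qquad(g\in\langle\cQ\rangle).
\end{equation}
Conversely, if $\delta(q)>0$ then
\begin{equation}\label{growth2}
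\deg\sigma_q^r\omega\ge r\delta(q)-O_q(1).
\end{equation}
To see this, work in the ring $\cD[\tau]$ with $\tau a=\sigma_q(a)\tau$, and give $a\tau^l$ the size $\deg a+l\delta(q)$. The least and greatest exponents of the terms of maximal size are both additive under multiplication. The polynomial $f=\tau^s-\sum a_l\tau^l$ has at least two terms of maximal size, and hence so does each nonzero multiple of $f$. For $r\ge s$, write $\tau^r=uf+\sum_{l<s}b_l\tau^l$. It follows that some $b_l\tau^l$ has size at least $r\delta(q)$. Since $\sigma_q^r\omega=\sum b_l\sigma_q^l\omega$, and the vectors $\sigma_q^l\omega$ with $l<s$ are independent, we obtain~\eqref{growth2}.

We claim that if $\cQ\subset\cP_x$ is $(\eta,h(x))$-large and $c'\ge0$, then
\begin{equation}\label{claim}
\delta(p)\le c'\log\bigl((1-\eta)p\bigr)\ \text{ for all }p\in\cQ
\quad\Longrightarrow\quad
\delta(q)\le c'\log q\ \text{ for all }q\in\cP_x.
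\end{equation}
Fix $q$ with $\delta(q)>0$, let $r$ be large, and put $T=r\log q$ and $A_0=1+h(x)$. Define $\lambda$ on $\langle\cQ\rangle$ by $\lambda(p)=\log((1-\eta)p)$ and $\lambda(gg')=\lambda(g)+\lambda(g')$, and let
\[
S=\{g\in\langle\cQ\rangle:\lambda(g)\le T+\log\max\cQ\}.
\]
Then $\#S\le T^{O(1)}$. Lemma~\ref{small} with $m=\lfloor\sqrt T\rfloor$ gives a weight $w$ with $h(w)=h(x)$ and $d_w(x_g)\le1/A_0$ for $g\in S$. In fact,
\[
d_w(x_g)\le\exp(\lambda(g)-T)/A_0\qquad(g\in S).
\]
This is clear if $\lambda(g)\ge T$. If $\lambda(g)<T$, then $gp\in S$ for all $p\in\cQ$, and the bound follows by downward induction from Lemma~\ref{lower} with $y=x_g$ and $A=A_0\exp(T-\lambda(g))$.

Taking $g=1$ gives $d_w(x)\le1/(q^rA_0)$. By Lemma~\ref{upper}, $\sigma_q^rx$ is algebraic over $K(w)$. Thus $\sigma_q^r\omega$ lies in the $\cB$-span of the $\sigma_g\omega$ with $g\in S_m$. From~\eqref{growth1} and~\eqref{growth2},
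\[
r\delta(q)\le c'T+O(\sqrt T).
\]
Letting $r\to\infty$ proves~\eqref{claim}.

Put $c=\sup_{q\in\cP_x}\delta(q)/\log q$. It is positive since $\delta(\ell)=1$, and finite by~\eqref{claim} with $\cQ=\cQ_0$. Apply Lemma~\ref{primes}(ii) to $N!\,c$. By~\eqref{discrete}, each $p\in\cP_x$ with $\{N!\,c\log p\}\ge\varepsilon$ satisfies
\[
\delta(p)\le c\log p-\varepsilon/N!<c\log\bigl((1-\eta)p\bigr),
\]
provided that $\eta$ is small in terms of $c$, $\varepsilon$ and $N$. Some finite set of these primes is $(\eta,h(x))$-large. Hence~\eqref{claim} applies with some $c'<c$, which contradicts the definition of $c$.
\end{proof}

\paragraph{Finite generation}
It remains to pass from algebraic dependence to rational dependence. For a nonzero polynomial $\Phi$ over $K$, put
\[
\mathrm m(\Phi)=\sum_v\frac{[K_v:\Q_v]}{[K:\Q]}\log M_v(\Phi),
\]
where $M_v$ is the Mahler measure at an infinite place and the Gauss norm at a finite place. This is additive on products, and it is nonnegative by the product formula. The following is Zhang's inequality on successive minima~\cite[Theorem 1.10]{Zhang} for a hypersurface in a torus, whose normalised height is $\mathrm m(\Phi)$; see~\cite{DP}.

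\begin{lemma}\label{zhang}
Let $\Phi$ be an irreducible polynomial over $K$ in $n+1$ variables which is not a monomial. If the points of $\{\Phi=0\}\subset\mathbb G_m^{n+1}\subset\PP^{n+1}$ of height at most $B$ are Zariski dense in this hypersurface, then
\[
\mathrm m(\Phi)\le(n+1)B\deg\Phi.
\]
\end{lemma}

\begin{lemma}\label{rational}
Let $C_0\ge1$ and let $p\in\cP$ be sufficiently large in terms of $C_0$ and $k$. Let $t=\{t_1,\ldots,t_n\}\subset\cB$ be algebraically independent, with $n\ge1$. Let $y\in\cB$ be nonzero and put $z=\sigma_py$. If the numbers
\[
n,\quad h(t_1),\ldots,h(t_n),\quad h(y),\quad p\,d_{[t]}(y),\quad d_{[t]}(z)
\]
are all at most $C_0$, then $z\in K(t,y)$.
\end{lemma}
\begin{proof}
Put $F=K(t,y,z)$, $N=[F:K(t)]$ and $s=z-y^p$. Let $\nu_0$ be the Gauss valuation of $K(t)$ above $\fp$, with $\nu_0(p)=e$, extended to an algebraic closure of $K(t)$. Consider the $N$ embeddings $\iota$ of $F$ over $K(t)$ into this closure. Call $\iota$ \emph{good} if $\nu_0(\iota s)\ge1/2$, and \emph{bad} otherwise. We first show that the number $N'$ of bad embeddings is less than $N/4$.

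Suppose that $N'\ge N/4$. Choose a basis $\beta_1,\ldots,\beta_N$ of $F/K(t)$ consisting of monomials in $y$ and $z$. Since the matrix $(\iota\beta_l)$ is invertible, we may order the basis so that its submatrix with $\iota$ bad and $l\le N'$ is invertible. Let $\varepsilon$ be small and then $D$ large, and put
\[
\gamma=\frac1{100C_0},\qquad j=\lfloor\gamma D\rfloor,\qquad w=[t]+\varepsilon[y]+\varepsilon[z],\qquad U=\bigoplus_{l\le N'}\beta_lV(D[t]).
\]
Then $U\subseteq V(Dw)$ and $\dim U\sim N'D^n$. Both $s^jU$ and $V(Dw)$ are contained in $V(D(w+\gamma p[y]+\gamma[z]))$. By~\eqref{hilbert} and~\eqref{hodge}, this space has dimension at most $1.03ND^n$, while $R=\dim V(Dw)\ge ND^n$. Therefore
\[
W=s^jU\cap V(Dw)\qquad\text{satisfies}\qquad\dim W\ge R/5.
\]

Define $I_p^{\,\cdot}$ using the weight $Dw$ and the element $y$. Let $f\in W\cap\Lambda_p(Dw)$, and write $f=s^ju$ with $u=\sum_{l\le N'}a_l\beta_l$ and $a_l\in V(D[t])$. In what follows, implied constants are independent of $\varepsilon$, $D$ and $f$. For every $\iota$ we have $\nu_0(\iota f)\ge-O(\varepsilon D)$. Hence $\nu_0(\iota u)\ge-j/2-O(\varepsilon D)$ for bad $\iota$, and inverting the submatrix gives
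\[
\nu_0(a_l)\ge-j/2-O(\varepsilon D+1)\qquad(l\le N').
\]
So $u$ is a combination of monomials of $Dw$ whose coefficients satisfy the same bound. By~\eqref{frob}, it follows that $f=s^ju\in I_p^{\gamma D/3}$. Since $W\cap\Lambda_p(Dw)$ is a direct summand of $\Lambda_p(Dw)$, we may apply Lemma~\ref{determinant} with $\Lambda_p'$ a complement, $j_p=\gamma D/3$ and $R_p\le4R/5$. Dividing by $D$ and letting $D\to\infty$ gives
\[
\frac\gamma{15}\log p\le k(C_0^2+2C_0),
\]
which is false for large $p$. Thus $N'<N/4$.

Now suppose that $r=[F:K(t,y)]\ge2$. Put
\[
\Theta=\prod(\iota z-\iota'z)\in K(t)^\times,
\]
where the product is over the $N(r-1)$ ordered pairs of distinct embeddings which agree on $K(t,y)$. In at least half of these pairs both embeddings are good, and then $\nu_0(\iota z-\iota'z)\ge1/2$. Let $\Phi\in K[t,Z]$ be the power of the irreducible equation of $(t,z)$ which has degree $N$ in $Z$, so that
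\[
\Phi=a(t)\prod_\iota(Z-\iota z).
\]
Each $\iota$ occurs in $2(r-1)$ factors of $\Theta$. By Gauss's lemma at the primes of $K[t]$, the element $a^{2(r-1)}\Theta$ lies in $K[t]$. We bound it by Gauss's lemma at the finite places of $K$ and by Jensen's formula at the infinite places, keeping the saving at $\fp$. This gives
\[
0\le\mathrm m\bigl(a^{2(r-1)}\Theta\bigr)\le2(r-1)\,\mathrm m(\Phi)+N(r-1)\Bigl(\log2-\frac{\log p}{4k}\Bigr).
\]
On the other hand, the degrees of $\Phi$ in $t_1,\ldots,t_n$ add up to $Nd_{[t]}(z)$, so $\deg\Phi\le N(1+C_0)$. For almost all $i$, the $i$-th term of $(t,z)$ is a point of $\{\Phi=0\}\subset\mathbb G_m^{n+1}$ of height at most $(n+1)C_0+1$. These points and their conjugates are Zariski dense in the hypersurface, since $(t,z)$ is its generic point. Lemma~\ref{zhang} therefore bounds $\mathrm m(\Phi)/N$ in terms of $C_0$. This bounds $p$, a contradiction.
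\end{proof}

\begin{lemma}\label{generation}
Every finitely generated extension of $K$ in $\cB$ is contained in a finitely generated field $F\subset\cB$ such that $\sigma_qF\subseteq F$ for all sufficiently large $q\in\cP$.
\end{lemma}
\begin{proof}
By taking composita, it suffices to treat $K(x)$. If $x$ is algebraic over $K$, then $x\in L$ and we take $F=K(x)$. Otherwise put
\[
F=K(x,\,x_p:p\in\cP_x).
\]
Its transcendence degree $n$ is finite by Lemma~\ref{finite}. Let $C$ be given by Lemma~\ref{primes}(i) for $\eta=1/2$ and $B=h(x)$. For large $Q$, apply Lemma~\ref{degrees}(i) to $\{x_p:p\in\cP_x\cap[Q/C,Q)\}$ to get an algebraically independent subset $t$ with $d_{[t]}\le n$ on this set. Since $h([t])\le nh(x)$, Lemma~\ref{lower} with $A=Q/(2nC)$ gives
\begin{equation}\label{window}
d_{[t]}(x)<2nC/Q.
\end{equation}
In particular, $t$ is nonempty.

First take $Q=q$, where $q\in\cP$ is large. Lemma~\ref{upper} with $A=1/(2nC)$ gives $d_{[t]}(x_q)<14nC$. By Lemma~\ref{rational},
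\[
x_q\in K(x,\,x_p:p\in\cP_x,\ p<q).
\]
As this holds for all large $q$, the field $F$ is finitely generated.

Next fix $p,q\in\cP_x$, with $q$ large enough for Lemma~\ref{rational} to apply with $C_0=n+h(x)$, and let $Q\to\infty$. By~\eqref{window} and two applications of Lemma~\ref{upper}, with $A$ proportional to $Q$, both $d_{[t]}(x_p)$ and $d_{[t]}(x_{pq})$ tend to $0$. For large $Q$, Lemma~\ref{rational} gives $\sigma_qx_p\in K(t,x_p)\subseteq F$. Hence $\sigma_qF\subseteq F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
There are countably many proper closed subsets of $Y$ over $K$. Choose $P_i\in\Sigma$ outside the first $i$ of them. Then $f\mapsto(f(P_i))$ embeds $K(Y)$ in $\cB$. Let $F\supseteq K(Y)$ be given by Lemma~\ref{generation}. Choose generators of $F$, and let $X$ be the affine variety defined by the relations among them over $K$. The inclusion $K(Y)\subseteq F$ defines $\pi$, and the commuting embeddings $\sigma_p:F\to F$ define the maps $\psi_p$.

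Let $P_i'$ be the point whose coordinates are the $i$-th terms of the generators. Each of the following countably many conditions holds for almost all $i$: that $P_i'$ lies in a given nonempty open subset of $X$, that $\pi(P_i')=P_i$, and that $\psi_p(P_i')=\sigma_p(P_i')$ for a given $p$. A diagonal subsequence has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the set is Zariski dense. As in the previous proof, we obtain $K(Y)\subseteq F\subset\cB$, with $F$ finitely generated and $\sigma_pF\subseteq F$ for all large $p\in\cP$. Let $Y'$ and $X$ be smooth projective models of $K(Y)$ and $F$, and put $b=\dim Y$ and $n=\dim X$. Since the Kodaira dimension is positive, for some $r$ there are nonzero sections $\omega_0,\omega_1$ of $(\Omega^b_{Y'})^{\otimes r}$ such that $y=\omega_1/\omega_0$ is transcendental over $K$.

For large $p$, the embedding $\sigma_p:K(Y)\to F$ defines a dominant rational map $X\dashrightarrow Y'$, regular outside a set of codimension at least two. Pulling back $\omega_0$ and $\omega_1$ gives two nonzero global sections of the vector bundle $(\Omega_X^b)^{\otimes r}$, whose ratio is $\sigma_py$. Fix a basis of this bundle over $F$. The coordinates of its global sections span a finite dimensional $K$-subspace $W\subset F$ which does not depend on $p$. Thus every $\sigma_py$ is a quotient of two elements of $W$.

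Let $w=[S]$, where $S\subset F$ is a finite set containing generators of $F$ and a basis of $W$. Then $\sigma_py$ is a quotient of two sections of $H_w$. Hence $H_w-H_{\sigma_py}$ is effective on a normal model on which both classes are defined, and
\[
d_w(\sigma_py)\le n\qquad\text{for all large }p\in\cP.
\]
Let $C$ be given by Lemma~\ref{primes}(i) for $\eta=1/2$ and $B=h(y)$. Lemma~\ref{lower}, with $\cQ=\cP\cap[Q/C,Q)$ and $A=Q/(2nC)$, gives $d_w(y)<2nC/Q$ for all large $Q$. Therefore $d_w(y)=0$, which is impossible because $y$ is transcendental over $K$.
\end{proof}

\end{document}
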